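\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fr}{fr}

\begin{document}
\title{Transition from coalescing to chaotic behavior for heavy particles in incompressible random flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study heavy particles carried by incompressible random flows with a finite correlation time. These include the two-dimensional stochastic Navier--Stokes equations at any viscosity. We prove that, as the Stokes time $\tau$ tends to infinity, the $2d$ Lyapunov exponents of a particle are $(\gamma_i+o(1))\tau^{-2/3}$, where the $\gamma_i$ are the exponents of a white noise equation. Exactly $d$ of them are positive, and a cloud of particles becomes uniformly distributed in space. This establishes the large Stokes number asymptotics predicted by Bec, Cencini and Hillerbrand. We also construct a homogeneous, incompressible Gaussian flow in which, at an intermediate Stokes time, all of the exponents are negative.
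\end{abstract}

\noindent{\footnotesize\textbf{Key Words:} Inertial Particles, Lyapunov Exponents, Stochastic Navier--Stokes Equations, Path Coalescence, Averaging, Lyapunov Functions.}

\section{Introduction}

Whether heavy particles suspended in a moving fluid spread out or gather together is a basic question in the physics of clouds and aerosols. The first quantity to examine is the top Lyapunov exponent. For fluid particles, conservation of volume makes it nonnegative, and Furstenberg's criterion can be used to show that it is positive, even when the fluid obeys the stochastic Navier--Stokes equations \cite{BBPS, CR}. Heavy particles are subject to friction, so phase volume contracts and this argument is lost. Their exponents have therefore been studied mostly in a model where the velocity gradient is replaced by white noise. In this work we return to the flows which that model is meant to describe.

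Our main tool, as in \cite{BHW}, is a Lyapunov function. The fluid has infinitely many degrees of freedom and the particle samples it in a biased way, so we do not look for a function on the full state space. We construct functions for a limiting diffusion instead. We then show that Dynkin's formula for this diffusion holds, in time average and up to a small error, along each true trajectory. This is a pathwise version of the perturbed test function method \cite{KUS}, with the corrector of Gordin \cite{GOR}. A related rescaling gives the power $2/3$ for planar nilpotent systems in \cite{BG, PW}.

In what follows, $d\ge2$ and $u_t(x)$ is a random divergence-free vector field on $\T^d=(\R/2\pi\Z)^d$. A particle with Stokes time $\tau>0$ moves according to
\begin{equation}\label{particle}
\dot x_t=v_t,\qquad \tau\dot v_t=u_t(x_t)-v_t .
\end{equation}
Bec, Cencini and Hillerbrand \cite{BCH} argued that for large $\tau$ the gradient $\nabla u_t(x_t)$ acts as a white noise. They predicted that the top exponent is positive and of order $\tau^{-2/3}$; see also \cite{BCHT, HOR}. Simulations indicate that sufficiently heavy particles fill the whole domain \cite{BEC}. For an isotropic planar flow, the white noise approximation leads to the equation
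\begin{equation}\label{planar}
dZ_t=(cZ_t-Z_t^2)\,dt+\sqrt{2\kappa_1}\,dB^{(1)}_t+i\sqrt{2\kappa_2}\,dB^{(2)}_t
\end{equation}
for the complex ratio of velocity difference to separation. Here $c\le 0$ accounts for friction. Gaw\c edzki, Herzog and Wehr \cite{GHW} proved that \eqref{planar} is ergodic, and Birrell, Herzog and Wehr \cite{BHW} extended this to a family of quadratic equations. Both papers take the white noise approximation as their starting point. For flows correlated in time, a random attractor is constructed in \cite{SS}, and the small mass limit is studied in \cite{CFX}.

Here we prove the predictions for large $\tau$ directly from \eqref{particle}. We assume only that the flow is homogeneous, mixing and nondegenerate, and we verify these assumptions for the two-dimensional stochastic Navier--Stokes equations. To our knowledge, neither the asymptotics nor the positivity of the exponent for large $\tau$ has been proved before in that setting.

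It is natural to ask whether $\tau$ needs to be large at all. A negative top exponent, known as \emph{path coalescence}, is found in the isotropic white noise model only for compressible flows \cite{MW, MWD}. Particles can also be trapped near a minimum of the turbulent intensity in an inhomogeneous flow \cite{BFF}. We show that path coalescence can occur in a flow which is incompressible, homogeneous and Gaussian. The mechanism is Kapitza's averaged force in a rapidly oscillating field \cite[\S30]{LL}.

Section \ref{results} contains the hypotheses, the theorems, and the lemmas on which they rest. The averaging lemmas are proved in Section \ref{averaging}. In Section \ref{lyapunov} we construct Lyapunov functions and deduce the results for large $\tau$. Section \ref{ns} treats the Navier--Stokes equations, and Section \ref{coalescence} gives the example of coalescence.

\section{Main Results}\label{results}

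We write $\|\cdot\|$ for the norm of $\mathcal E=C^2(\T^d;\R^d)$, and also for operator norms. The state of the fluid is a stationary ergodic process $\xi_t$, $t\in\R$. It is Markov with respect to a filtration $\F_t$ and has semigroup $P_s$. The velocity $u_t=U(\xi_t)\in\mathcal E$ is divergence-free and continuous in $t$. Set $U_s=P_sU$, so that
\[
E[u_{t+s}\mid\F_t]=U_s(\xi_t).
\]
Write $u_t(x)=\sum_m\hat u_m(t)e^{im\cdot x}$. Our hypotheses are the following.
\begin{description}
\item[(H1)] The law of the process $u$ is invariant under translations of $\T^d$, and $E\|u_0\|^p<\infty$ for all $p$.
\item[(H2)] There are $C,c>0$ such that $E\|U_s(\xi_0)\|\le Ce^{-cs}$ for $s\ge0$.
\item[(H3)] For $m=e_i$ and for $m=e_i+e_j$, $i\ne j$, the matrix
\[
D_m=\re\int_{-\infty}^{\infty}E\big[\hat u_m(s)\hat u_m(0)^*\big]\,ds
\]
is positive definite on $m^\perp$.
\end{description}
By interpolation, (H2) holds in every $L^p$, with constants depending on $p$. It implies $Eu_0=0$. Each $D_m$ is symmetric and nonnegative, $D_mm=0$, and $\sum_m|m|^2\tr D_m<\infty$ by Parseval's identity.

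Let $S_t$ be the matrix-valued Brownian motion with $E[S^{ij}_tS^{kl}_t]=t\sum_m m_jm_lD_m^{ik}$. The limiting diffusion is
\begin{equation}\label{white}
d\rho=\chi\,dt,\qquad d\chi=dS_t\,\rho ,\qquad z=(\rho,\chi)\in\R^{2d}.
\end{equation}
The It\^o and Stratonovich forms of \eqref{white} agree. Its generator is
\[
L=\chi\cdot\nabla_\rho+A(\rho):\nabla_\chi^2,\qquad A(\rho)=\frac12\sum_m(m\cdot\rho)^2D_m .
\]
We denote its fundamental matrix by $M_t$ and its Lyapunov exponents by $\gamma_1\ge\dots\ge\gamma_{2d}$.

Put $\eps=\tau^{-1/3}$. Let $J_t$ be the derivative of the flow of \eqref{particle}, written in the coordinates $\rho=\delta x$, $\chi=\eps^{-2}\delta v$. Let $s_1(t)\ge\dots\ge s_{2d}(t)$ be its singular values. The choice of coordinates does not affect their exponential growth rates. The initial state $(x_0,v_0)$ may be any $\F_0$-measurable random variable.

For a process $F_t$ we set
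\[
\av{F_t}=\limsup_{T\to\infty}\Big|\frac1T\int_0^TF_t\,dt\Big| .
\]
Except in Section \ref{coalescence}, a statement $Q=o(1)$ has the following meaning. There is a nonrandom function $r(\tau)$, tending to $0$ as $\tau\to\infty$ and independent of the initial data, such that $|Q|\le r(\tau)$ almost surely.

We can now state the results. The first two describe heavy particles in any flow satisfying the hypotheses. The third supplies the principal example, and the fourth shows that the restriction to large $\tau$ cannot be dropped.

\begin{theorem}\label{theorem1}
Assume \emph{(H1)--(H3)}. Then:
\begin{description}
\item[(1)] The $\gamma_i$ are distinct and $\gamma_{2d+1-i}=-\gamma_i$. In particular, $\gamma_d>0>\gamma_{d+1}$.
\item[(2)] For $i=1,\dots,2d$,
\[
\limsup_{t\to\infty}\Big|\tau^{2/3}\,\frac{\log s_i(t)}{t}-\gamma_i\Big|=o(1).
\]
\item[(3)] The diffusion \eqref{white} has a unique invariant probability measure $\mu$ on the projective space of $\R^{2d}$. For every continuous function $f$ on that space and every $z_0\ne0$,
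\[
\Big\langle f(J_tz_0)-\int f\,d\mu\Big\rangle=o(1).
\]
\end{description}
\end{theorem}

\begin{theorem}\label{theorem2}
Assume \emph{(H1)--(H3)}. Release a cloud of particles according to any nonatomic probability measure on $\T^d\times\R^d$. Let $n_t$ be its spatial distribution at time $t$ for a given realization of the flow, and let $\bar n$ be normalized Lebesgue measure. Then for $s>d/2$,
\[
\av{\|n_t-\bar n\|^2_{H^{-s}}}=o(1).
\]
\end{theorem}

Consider next the Navier--Stokes equations on $\T^2$ for the vorticity $\omega$, with $u=\nabla^\perp\Delta^{-1}\omega$:
\begin{equation}\label{NS}
d\omega=(\nu\Delta\omega-u\cdot\nabla\omega)\,dt+\sum_{m\in\mathcal Z}\sigma_m\big(\cos(m\cdot x)\,dW_m+\sin(m\cdot x)\,dW_m'\big).
\end{equation}
Here $\mathcal Z\subset\Z^2\setminus\{0\}$ is finite, $\sigma_m>0$, and the $W_m,W_m'$ are independent Brownian motions.

\begin{theorem}\label{theorem3}
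Suppose that $\mathcal Z$ contains $(1,0)$, $(0,1)$ and $(1,1)$. Then for every $\nu>0$ and all $\sigma_m>0$, the stationary solution of \eqref{NS} satisfies \emph{(H1)--(H3)}. Hence Theorems \ref{theorem1} and \ref{theorem2} hold for it.
\end{theorem}

\begin{theorem}\label{theorem4}
There are a Gaussian flow on $\T^2$ satisfying \emph{(H1)--(H3)} and constants $\tau_*,c>0$ with the following property. For $\tau=\tau_*$ and every initial state, almost surely,
\[
\limsup_{t\to\infty}\frac1t\log\|J_t\|\le-c .
\]
\end{theorem}

In the flow of Theorem \ref{theorem4}, the top exponent is thus nonnegative for fluid particles, negative at $\tau=\tau_*$, and positive for all large $\tau$.

Theorems \ref{theorem1} and \ref{theorem2} will follow from three lemmas. The first two transfer Dynkin's formula from the limit to the true system. The third provides the functions to which it is applied. We also write $L$ for the generator of the diffusion $(\wedge^kM_t)z$ on $\wedge^k\R^{2d}$. A smooth function $V$ on $\wedge^k\R^{2d}\setminus\{0\}$ is called \emph{logarithmic} if $V(rz)=V(z)+c\log r$ for all $r>0$ and some constant $c$.

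\begin{lemma}\label{lem1}
Let $V$ be logarithmic and $z_t=(\wedge^kJ_t)z_0$, with $z_0\ne0$. Then
\[
\Big\langle \eps^{-2}\frac{d}{dt}V(z_t)-LV(z_t)\Big\rangle=o(1).
\]
\end{lemma}

For two solutions $(x,v)$ and $(\tilde x,\tilde v)$ of \eqref{particle} with distinct initial states, put $y=x-\tilde x\in\T^d$ and $\chi=\eps^{-2}(v-\tilde v)$. We write $|y|$ for the distance from $y$ to $0$. Define
\[
\tilde L=\chi\cdot\nabla_y+\tilde A(y):\nabla_\chi^2,\qquad \tilde A(y)=\sum_m(1-\cos m\cdot y)D_m .
\]

\begin{lemma}\label{lem2}
Let $z_t=(y_t,\chi_t)$. Suppose that $F$ satisfies one of the following conditions.
\begin{description}
\item[(a)] $F$ is smooth on $\T^d\times\R^d$, and its derivatives of orders $1,2,3$ are bounded.
\item[(b)] $F$ is smooth away from $0$, vanishes for $|z|\ge1$, and $|\nabla^jF(z)|\le C|z|^{-j}$ for $j=1,2,3$.
\end{description}
Then $\av{\eps^{-2}\frac{d}{dt}F(z_t)-\tilde LF(z_t)}=o(1)$.
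\end{lemma}

\begin{lemma}\label{lem3}
Theorem \ref{theorem1} \textbf{(1)} holds, and the measure $\mu$ is unique. Moreover, for each $k$ and each $\eta>0$ there is a logarithmic function $V$, with $c=1$, such that
\[
|LV-(\gamma_1+\dots+\gamma_k)|\le\eta\qquad\text{on }\wedge^k\R^{2d}\setminus\{0\}.
\]
\end{lemma}

We record a consequence for the Lyapunov (Kaplan--Yorke) dimension, which is the usual measure of clustering in simulations \cite{BEC}.

\begin{corollary}
Assume \emph{(H1)--(H3)}. For any ergodic invariant probability measure of $(\xi_t,x_t,v_t)$, the Lyapunov exponents of the particle are $\lambda_i=(\gamma_i+o(1))\tau^{-2/3}$. The Lyapunov dimension is $2d-(d/\gamma_1+o(1))\tau^{-1/3}$.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{theorem1} \textbf{(2)} with the initial state drawn from that measure. By Liouville's formula, $\sum_i\lambda_i=-d/\tau$. For large $\tau$ the dimension is therefore
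\[
2d-1+\frac{\lambda_1+\dots+\lambda_{2d-1}}{|\lambda_{2d}|}=2d-\frac{d}{\tau|\lambda_{2d}|}. \qedhere
\]
\end{proof}

\begin{remark}
Suppose that $d=2$ and that $A$ is isotropic, so that $A(\rho)=\kappa_1\rho\otimes\rho+\kappa_2\rho^\perp\otimes\rho^\perp$. Regard $\rho$ and $\chi$ as complex numbers. Then $Z=\chi/\rho$ solves \eqref{planar} with $c=0$. Since $\rho$ vanishes only at isolated times, the image of $\mu$ is the invariant probability measure constructed in \cite{BHW}. Theorem \ref{theorem1} \textbf{(3)} identifies that measure as the limiting distribution of $\tau^{2/3}\delta v/\delta x$ for the true particles.
\end{remark}

\section{Averaging Along Trajectories}\label{averaging}

In this section we prove Lemmas \ref{lem1} and \ref{lem2}. The difficulty is that $\nabla u_t$ is evaluated at a point which depends on the past of $u$. A particle of speed $|v|$ therefore sees a mean gradient which may be of order $|v|$. This bias enters the linearized equation multiplied by $\eps$, while the exponents we seek are of order $\eps^2$. We must therefore show that $|v|$ is much smaller than $\eps$. The argument has three stages:
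\begin{description}
\item[Stage 0:] Time averages and conditional expectations.
\item[Stage 1:] Heavy particles are slow.
\item[Stage 2:] Averaging to second order.
\end{description}
By restricting to the events $\{|v_0|\le n\}\in\F_0$, we may assume that the initial velocities are bounded. Constants $C$ do not depend on $\tau\ge2$ or on the initial data.

\subsection{Stage 0}

The quantity $\av{\cdot}$ is a seminorm and obeys H\"older's inequality. If $F_t$ is a stationary functional of $\xi$, then $\av{|F_t|}=E|F_0|$ by the ergodic theorem. If $\sup_tE|F_t|^2<\infty$, the Borel--Cantelli lemma gives $t^{-1}\int_t^{t+h}|F_s|\,ds\to0$ almost surely. We may then shift time inside $\av{\cdot}$ by any bounded amount, and we may average over such shifts.

The formula
\begin{equation}\label{duhamel}
v_t=e^{-t/\tau}v_0+\frac1\tau\int_0^te^{-(t-s)/\tau}u_s(x_s)\,ds
\end{equation}
and Jensen's inequality give $\sup_tE|v_t|^p<\infty$ and $\av{|v_t|^p}\le E\|u_0\|^p$. Applying the preceding paragraph to $|v_t|^2$ and to its derivative, we also get $|v_t|^2/t\to0$.

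\begin{proposition}\label{lag}
Let $H_t$ be a measurable process such that $H_t$ is $\F_{t+h}$-measurable, $E[H_t\mid\F_t]=0$, and $\sup_tE|H_t|^2<\infty$. Then $\av{H_t}=0$ almost surely.
\end{proposition}

\begin{proof}
The variable $I_n=\int_{nh}^{(n+1)h}H_t\,dt$ is $\F_{(n+2)h}$-measurable, and $E[I_n\mid\F_{nh}]=0$. Thus $(I_{2n})$ and $(I_{2n+1})$ are martingale difference sequences bounded in $L^2$. The strong law of large numbers applies to each.
\end{proof}

\subsection{Stage 1}

Following an idea from the theory of stochastic acceleration \cite{KP}, we compare the trajectory with a straight line.

\begin{proposition}\label{slow}
Almost surely, $\av{|v_t|^2}\le C(\log\tau)^2/\tau$.
\end{proposition}

\begin{proof}
We have $\frac\tau2\frac{d}{dt}|v_t|^2=v_t\cdot u_t(x_t)-|v_t|^2$. Hence, for any $h\ge1$,
\[
\av{|v_t|^2}=\av{v_{t+h}\cdot u_{t+h}(x_{t+h})}.
\]
Put $K_t=h^{-1}\int_t^{t+h}(\|u_s\|+|v_s|)\,ds$. By \eqref{particle},
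\[
|v_{t+h}-v_t|\le hK_t/\tau,\qquad |x_{t+h}-x_t-hv_t|\le h^2K_t/\tau .
\]
It follows that
\[
\big|v_{t+h}\cdot u_{t+h}(x_{t+h})-v_t\cdot u_{t+h}(x_t+hv_t)\big|\le \frac{Ch^2}{\tau}(1+|v_t|)K_t\|u_{t+h}\| .
\]
By H\"older's inequality, the time average of the right side is at most $Ch^2/\tau$.

Both $v_t$ and $x_t+hv_t$ are $\F_t$-measurable. So Proposition \ref{lag} allows us to replace $u_{t+h}$ by $U_h(\xi_t)$ in the term $v_t\cdot u_{t+h}(x_t+hv_t)$. By (H2), the resulting average is at most $Ce^{-ch}$. Take $h$ to be a large multiple of $\log\tau$.
\end{proof}

Set $b_t=\eps^2+|v_t|+|\tilde v_t|$, omitting the last term when there is only one particle. Since $\tau^{-1/2}=\eps^{3/2}$, Proposition \ref{slow} gives
\begin{equation}\label{bsmall}
\eps^{-1}\av{b_t^2}^{1/2}=o(1).
\end{equation}

\subsection{Stage 2}

Define $\Theta_t=\int_0^\infty U_s(\xi_t)\,ds$. This is a stationary process in $\mathcal E$ with finite moments of all orders. For a bounded bilinear form $\psi$ on $\mathcal E$, put
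\[
\mathcal M(\psi)=E\,\psi(u_0,\Theta_0)=\int_0^\infty E\,\psi(u_0,u_s)\,ds .
\]
When $\psi$ is random, it is held fixed in these expectations.

\begin{proposition}\label{second}
Let $\phi_t$ and $\psi_t$ be adapted families of linear and bilinear forms on $\mathcal E$. Suppose that $\phi_t(f)$ and $\psi_t(g,f)$ are $C^1$ in $t$ for all $f,g\in\mathcal E$. Suppose also that, with a constant $K$ independent of $\tau$ and of the initial data,
\begin{align*}
\|\phi_t\|+\|\psi_t\|&\le K,\\
|\dot\phi_t(f)-\eps\psi_t(u_t,f)|&\le Kb_t\|f\|,\\
|\dot\psi_t(g,f)|&\le K(b_t+\eps\|u_t\|)\|g\|\,\|f\| .
\end{align*}
Then $\av{\eps^{-1}\phi_t(u_t)-\mathcal M(\psi_t)}=o(1)$.
\end{proposition}

\begin{proof}
For fixed $h$ we have $\phi_{t+h}(u_{t+h})=\phi_t(u_{t+h})+\int_0^h\dot\phi_{t+s}(u_{t+h})\,ds$. Shifting time in each term gives
\[
\Big\langle\phi_t(u_t)-\phi_t(u_{t+h})-\dot\phi_t\Big(\int_0^hu_{t+s}\,ds\Big)\Big\rangle=0 .
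\]
By Proposition \ref{lag}, we may replace $u_{t+h}$ and $u_{t+s}$ here by $U_h(\xi_t)$ and $U_s(\xi_t)$. Letting $h\to\infty$ and using (H2), we obtain
\[
\av{\phi_t(u_t)-\dot\phi_t(\Theta_t)}=0 .
\]
The hypothesis on $\dot\phi_t$, the Cauchy--Schwarz inequality and \eqref{bsmall} now give
\begin{equation}\label{firstorder}
\av{\eps^{-1}\phi_t(u_t)-\psi_t(u_t,\Theta_t)}=o(1).
\end{equation}

Regard $\psi_t$ as a linear form on the projective tensor product of $\mathcal E$ with itself, which is a separable Banach space. Put $q_t=u_t\otimes\Theta_t-E[u_0\otimes\Theta_0]$. Then $\psi_t(u_t,\Theta_t)-\mathcal M(\psi_t)=\psi_t(q_t)$. Average this over time shifts $s\in[0,T]$, and replace $\psi_{t+s}$ by $\psi_t$ using the hypothesis on $\dot\psi_t$. We find
\[
\av{\psi_t(q_t)}\le K\,E\Big\|\frac1T\int_0^Tq_s\,ds\Big\|+CKT\big(\eps+\av{b_t^2}^{1/2}\big).
\]
The first term does not depend on $\tau$. It tends to $0$ as $T\to\infty$ by the mean ergodic theorem for Bochner integrable processes. For fixed $T$, the second term is $o(1)$. Together with \eqref{firstorder}, this proves the proposition.
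\end{proof}

Introduce the block matrices
\[
B=\begin{pmatrix}0&I\\0&0\end{pmatrix},\qquad N(S)=\begin{pmatrix}0&0\\S&0\end{pmatrix},\qquad \Pi=\begin{pmatrix}0&0\\0&I\end{pmatrix},
\]
and let $N_{ij}=N(e_i\otimes e_j)$. We use the same letters for the linear vector fields which these matrices induce on exterior powers. The $N_{ij}$ commute with one another, and
\[
L=B+\frac12\sum_{i,j,p,q}E[S_1^{ij}S_1^{pq}]\,N_{ij}N_{pq}.
\]

\begin{proof}[Proof of Lemma \ref{lem1}]
The linearization of \eqref{particle} is $\dot J_t=\big(\eps^2B+\eps N(\nabla u_t(x_t))-\eps^3\Pi\big)J_t$. Hence
\[
\frac{d}{dt}V(z_t)=\eps^2BV(z_t)-\eps^3\Pi V(z_t)+\eps\phi_t(u_t),\qquad \phi_t(f)=\sum_{i,j}\partial_jf_i(x_t)N_{ij}V(z_t).
\]
Put
\[
\psi_t(g,f)=\sum_{i,j,p,q}\partial_qg_p(x_t)\,\partial_jf_i(x_t)\,N_{pq}N_{ij}V(z_t).
\]
Derivatives of $V$ along linear vector fields are homogeneous of degree zero, and so they are bounded. The hypotheses of Proposition \ref{second} now follow from the chain rule. By (H1), $\mathcal M(\psi_t)$ does not depend on $x_t$. Because the $N_{ij}$ commute, the integral over $s>0$ which defines it is half of the integral over all $s$. Therefore $BV(z_t)+\mathcal M(\psi_t)=LV(z_t)$.
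\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
Write $[f]_t=f(x_t)-f(\tilde x_t)$. Then $\dot y=\eps^2\chi$ and $\dot\chi=\eps[u_t]_t-\eps^3\chi$. Consequently,
\[
\frac{d}{dt}F(z_t)=\eps^2\chi\cdot\nabla_yF-\eps^3\chi\cdot\nabla_\chi F+\eps\phi_t(u_t),\qquad \phi_t(f)=[f]_t\cdot\nabla_\chi F(z_t).
\]
Put $\psi_t(g,f)=[g]_t\otimes[f]_t:\nabla_\chi^2F(z_t)$. By (H1), $\mathcal M(\psi_t)=\tilde A(y_t):\nabla_\chi^2F(z_t)$.

In case \textbf{(a)}, the hypotheses of Proposition \ref{second} follow from
\[
\eps^2|\chi_t|\le b_t,\qquad \Big|\frac{d}{dt}[f]_t\Big|\le Cb_t\|f\| .
\]
The friction term is harmless, because $\av{\eps|\chi_t|}=o(1)$ by \eqref{bsmall}.

In case \textbf{(b)}, note that $z_t\ne0$ for all $t$. We use instead
\[
|[f]_t|\le C|z_t|\,\|f\|,\qquad \Big|\frac{d}{dt}[f]_t\Big|\le C\big(|v_t||y_t|+\eps^2|\chi_t|\big)\|f\|\le Cb_t|z_t|\,\|f\|,
\]
together with $|\dot z_t|\le C(\eps^2+\eps\|u_t\|)|z_t|$. These factors of $|z_t|$ cancel the singularities of the derivatives of $F$. In this case $\chi\cdot\nabla_\chi F$ is bounded, so the friction term is again harmless.
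\end{proof}

\section{Existence of Lyapunov Functions}\label{lyapunov}

\subsection{The white noise equation}

We use the following theorem, due to Furstenberg, Guivarc'h--Raugi and Gol'dsheid--Margulis \cite{GM, GR}; see \cite[Chapters 4 and 10]{BQ}.

\begin{theorem}\label{products}
Let $g_1,g_2,\dots$ be independent, identically distributed elements of $SL(n,\R)$ with $E\log\|g_1\|<\infty$. Suppose that the support of $g_1$ generates a Zariski dense semigroup. Then the Lyapunov exponents $\gamma_i$ are distinct, and there is a unique stationary probability measure on the projective space of $\R^n$. Moreover, uniformly over unit vectors $z\in\wedge^k\R^n$,
\[
\frac1TE\log\big|\wedge^k(g_T\cdots g_1)z\big|\longrightarrow\gamma_1+\dots+\gamma_k\qquad\text{as }T\to\infty .
\]
\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem3}]
The matrix $S_1$ is traceless, and for any matrix $Q$,
\[
E\big(\tr Q^TS_1\big)^2=\sum_m(Qm)\cdot D_m(Qm).
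\]
If this vanishes, then (H3) shows that every $e_i$ and every $e_i+e_j$ is an eigenvector of $Q$. So $Q$ is scalar. Thus the support of $S_1$ is the space of all traceless matrices.

By the support theorem \cite{SV}, the support of $M_1$ contains $e^{N(S)}e^B$ for every traceless $S$. The Zariski closure $G$ of the semigroup which it generates is a group. Hence $G$ contains the unipotent elements $e^B$ and $e^{N(S)}$, and its Lie algebra contains $B$ and $N(S)$. Now
\[
[[B,N(S)],N(S)]=-2N(S^2),\qquad [B,[B,N(Q)]]=\begin{pmatrix}0&-2Q\\0&0\end{pmatrix}.
\]
Choose $S$ with $\tr S^2\ne0$. The first identity shows that the Lie algebra contains $N(Q)$ for all $Q$. The second shows that it also contains all upper off-diagonal blocks. These two families generate $\mathfrak{sl}(2d,\R)$. Since $\det M_t=1$, Theorem \ref{products} applies to $g_n=M_nM_{n-1}^{-1}$. It gives distinct exponents and the uniqueness of $\mu$.

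Next we reverse time. If $(\rho,\chi)$ solves \eqref{white} on $[0,T]$, then $(\rho_{T-t},-\chi_{T-t})$ solves it with the Brownian motion $S_T-S_{T-t}$. Hence $M_T^{-1}$ and $M_T$ have the same singular values in law. This gives $\gamma_{2d+1-i}=-\gamma_i$.

Finally, set
\[
V(z)=\frac1T\int_0^TE\log\big|(\wedge^kM_t)z\big|\,dt .
\]
This function is smooth, since $\|M_t\|$ and $\|M_t^{-1}\|$ have finite moments of all orders. It is logarithmic with $c=1$, and
\[
LV(z)=\frac1T\Big(E\log\big|(\wedge^kM_T)z\big|-\log|z|\Big).
\]
By Theorem \ref{products}, any sufficiently large integer $T$ will do.
\end{proof}

\subsection{One particle}

\begin{proof}[Proof of Theorem \ref{theorem1}]
Part \textbf{(1)} is contained in Lemma \ref{lem3}. Take $V$ from that lemma. Since $V(z)-\log|z|$ is bounded, Lemma \ref{lem1} gives, for each $z_0\ne0$,
\[
\limsup_{t\to\infty}\Big|\frac{\log|(\wedge^kJ_t)z_0|}{\eps^2t}-(\gamma_1+\dots+\gamma_k)\Big|\le\eta+o(1).
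\]
Let $z_0$ run over a basis. The same bound then holds with $|(\wedge^kJ_t)z_0|$ replaced by $\|\wedge^kJ_t\|=s_1(t)\cdots s_k(t)$. Since $\eta$ is arbitrary, part \textbf{(2)} follows by taking differences in $k$.

For part \textbf{(3)} we may assume that $f$ is smooth. The function
\[
V(z)=\int_0^T(1-t/T)\,Ef(M_tz)\,dt
\]
is logarithmic with $c=0$, and it is bounded. It satisfies $LV=T^{-1}\int_0^TEf(M_tz)\,dt-f$. By compactness and the uniqueness of $\mu$, the first term converges uniformly to $\int f\,d\mu$ as $T\to\infty$. Lemma \ref{lem1} gives $\av{LV(J_tz_0)}=o(1)$ for each $T$, and the result follows.
\end{proof}

\subsection{Two particles}

We now prove Theorem \ref{theorem2}. Let $z_t=(y_t,\chi_t)$ be as in Lemma \ref{lem2}. For a set $O\subset\T^d\times\R^d$, put $\fr(O)=\av{\mathbf 1_O(z_t)}$. Call $O$ \emph{negligible} if $\fr(O)=o(1)$.

If $F$ is as in Lemma \ref{lem2} \textbf{(a)}, it grows at most linearly. Then $F(z_t)/t\to0$, and so
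\begin{equation}\label{dynkin}
\av{\tilde LF(z_t)}=o(1).
\end{equation}
We will cover the region where $k\cdot\chi$ is bounded by three sets, and use a different test function for each.

\begin{claim}
For $k\in\Z^d\setminus\{0\}$ and $r,R>0$, the set $\{|k\cdot\chi|\le R,\ |y|\ge r\}$ is negligible.
\end{claim}

\begin{proof}
Take $F=(1+(k\cdot\chi)^2)^{1/2}$. Then
\[
\tilde LF=\big(1+(k\cdot\chi)^2\big)^{-3/2}\,k\cdot\tilde A(y)k\ge0 .
\]
At most one of the vectors $m$ in (H3) is parallel to $k$. The others generate $\Z^d$ and satisfy $k\cdot D_mk>0$. Hence $k\cdot\tilde A(y)k>0$ for $y\ne0$. So $\tilde LF$ is bounded below by a positive constant on the set in question, and \eqref{dynkin} applies.
\end{proof}

\begin{claim}
For each $r'>0$ there is a constant $C$ such that, for $0<r\le1$,
\[
\fr\{|y|\le r,\ |\chi|\ge r'\}\le Cr+o(1).
\]
\end{claim}

\begin{proof}
Choose a smooth $2\pi$-periodic function $p$ with $p'=1$ on $[-r,r]$, $p'\ge-Cr$ and $|p|\le Cr$. Let
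\[
F=\sum_j\frac{p(y_j)\chi_j}{(r')^2+|\chi|^2}.
\]
Then $\chi\cdot\nabla_yF$ is at least $\frac12$ on the given set and at least $-Cr$ everywhere. Also $|\tilde A:\nabla_\chi^2F|\le Cr$, with $C$ depending on $r'$. Apply \eqref{dynkin}.
\end{proof}

Letting $r\to0$ in Claims 1 and 2, we see that every compact set not containing $0$ is negligible. The next claim is where the positivity of $\gamma_1$ enters. The use of a logarithmic function near the diagonal goes back to \cite{BS}.

\begin{claim}
For some $r_0>0$, the set $\{|z|\le r_0\}$ is negligible.
\end{claim}

\begin{proof}
By Lemma \ref{lem3} with $k=1$, there is a logarithmic $V$ with $c=1$ and $LV\ge\frac34\gamma_1$. As $y\to0$ we have $\tilde A(y)=A(y)+o(|y|^2)$. Hence $\tilde LV\ge\frac12\gamma_1$ for $0<|z|\le r_0$, provided $r_0<1/2$ is small.

Let $F$ be $V$ multiplied by a smooth cutoff which equals $1$ for $|z|\le r_0$ and $0$ for $|z|\ge2r_0$. Then $F$ is bounded above. So Lemma \ref{lem2} \textbf{(b)} gives
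\[
\limsup_{T\to\infty}\frac1T\int_0^T\tilde LF(z_t)\,dt\le o(1).
\]
It follows that $\frac12\gamma_1\fr\{|z|\le r_0\}\le C\fr\{r_0\le|z|\le2r_0\}+o(1)$. The right side is $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
Fix $k\in\Z^d\setminus\{0\}$. For $r\le r_0/2$, the set $\{|k\cdot\chi|\le R\}$ is covered by the sets in the three claims, with $r'=r_0/2$. Letting $r\to0$, we conclude that it is negligible for every $R$.

Now take
\[
F=e^{ik\cdot y}\,\frac{k\cdot\chi}{1+(k\cdot\chi)^2}.
\]
The function $\tilde LF-ie^{ik\cdot y}$ is bounded, and it tends to $0$ uniformly as $|k\cdot\chi|\to\infty$. Thus \eqref{dynkin} gives
\[
\av{e^{ik\cdot(x_t-\tilde x_t)}}=o(1)
\]
for any two distinct initial states.

Draw the two initial states independently from the initial law of the cloud. They are almost surely distinct, and the mean of $e^{ik\cdot(x_t-\tilde x_t)}$ over this choice is $|\int e^{ik\cdot x}\,dn_t|^2$. By the theorems of Fubini and Fatou,
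\[
\Big\langle\Big|\int e^{ik\cdot x}\,dn_t\Big|^2\Big\rangle=o(1).
\]
These coefficients are bounded by $1$, and $\sum_k(1+|k|^2)^{-s}<\infty$. Summing over $k\ne0$ finishes the proof.
\end{proof}

\section{Mixing and Controllability}\label{ns}

We prove Theorem \ref{theorem3}. Let $H$ be the space of mean zero functions in $L^2(\T^2)$, with norm $|\cdot|$. The set $\mathcal Z$ generates $\Z^2$ and contains vectors of different lengths. Under these conditions the following facts are known.
\begin{enumerate}
\item[(i)] Equation \eqref{NS} has a unique invariant probability measure $\pi$ on $H$ \cite{HM1}.
\item[(ii)] For every sufficiently small $\eta>0$ there are $C,c>0$ such that, for differentiable $\varphi:H\to\R$ \cite{HM2},
\[
\Big|P_t\varphi(w)-\int\varphi\,d\pi\Big|\le Ce^{-ct}e^{\eta|w|^2}\sup_{w'}e^{-\eta|w'|^2}\big(|\varphi(w')|+|D\varphi(w')|\big).
\]
\item[(iii)] For small $\eta$, $\int e^{\eta|w|^2}d\pi<\infty$. Every Sobolev norm has finite moments of all orders under $\pi$, and the stationary solution is continuous in every Sobolev space. For a fixed initial condition, the solution in $C([0,T];H)$ depends continuously on the path of the noise. See \cite[Chapter 2]{KS}.
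\end{enumerate}

\subsection{Mixing}

We take $\xi_t=\omega_t$. By (i), this process is ergodic. The law of the forcing is invariant under translations, so by uniqueness the same is true of the stationary solution. Together with (iii), this gives (H1). It also shows that $\int w\,d\pi=0$.

Apply (ii) to linear functionals of norm one. We get $|E_w\omega_t|\le Ce^{-ct}e^{\eta|w|^2}$. By Sobolev embedding and interpolation,
\[
\|U_t(w)\|\le C|E_w\omega_t|_{H^3}\le C|E_w\omega_t|^{1/2}\,|E_w\omega_t|_{H^6}^{1/2}.
\]
Integrate with respect to $\pi$ and use the Cauchy--Schwarz inequality. By stationarity and (iii), we obtain (H2).

\subsection{Controllability}

Fix $m\in\mathcal Z$. Let $e(x)=\cos(m\cdot x)$ and $\ell(w)=\int we\,dx$. Since $\hat u_m$ is a multiple of $m^\perp$ times the $m$th Fourier coefficient of $\omega$, (H3) will follow once we show that
\[
\varsigma^2=\lim_{T\to\infty}\frac1TE\Big(\int_0^T\ell(\omega_t)\,dt\Big)^2>0 .
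\]
By (ii), the function $g=\int_0^\infty P_t\ell\,dt$ is bounded on bounded subsets of $H$, and it belongs to $L^2(\pi)$. The process
\[
g(\omega_T)-g(\omega_0)+\int_0^T\ell(\omega_t)\,dt
\]
is a martingale with stationary increments, and its variance is $\varsigma^2T$. Suppose that $\varsigma=0$. Then for $\pi$-almost every $w$, the solution started at $w$ satisfies
\begin{equation}\label{coboundary}
\int_0^n\ell(\omega_t)\,dt=g(w)-g(\omega_n)\qquad\text{almost surely, for all }n\in\mathbb N .
\end{equation}
Fix such a $w$, and fix $0<\alpha<\nu/|m|$.

Replace the noise in \eqref{NS} by the constant control $\alpha\nu|m|^2e$, and let $\omega^*_t$ be the solution started at $w$. The function $\alpha e$ is a steady solution of the controlled equation. The energy estimate gives
\[
\frac12\frac{d}{dt}|\omega^*_t-\alpha e|^2\le-(\nu-\alpha|m|)\,|\omega^*_t-\alpha e|^2 ,
\]
so $\omega^*_t\to\alpha e$ exponentially fast.

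Wiener measure has full support. By (iii), for each $n$ the event $\sup_{t\le n}|\omega_t-\omega^*_t|\le1/n$ therefore has positive probability. On this event the left side of \eqref{coboundary} is at least $\alpha|e|^2n-C$, while the right side is at most $C$. Here $C$ does not depend on $n$. For large $n$ this is a contradiction, and Theorem \ref{theorem3} is proved. \qed

\section{Coalescence}\label{coalescence}

We now prove Theorem \ref{theorem4}. In this section $\tau$ is fixed before the small parameter $\delta$ below. The order in which all parameters are chosen is listed in the Appendix.

Let $m$ run over $\pm(1,0)$, $\pm(0,1)$ and $\pm(1,1)$. Let $\eta_m$ be independent stationary solutions of
\[
d\eta_m=-\eta_m\,ds+dW_m,
\]
where the real and imaginary parts of $W_m$ are independent standard Brownian motions. Smooth them by setting
\[
\zeta_m(s)=\beta\int_{-\infty}^se^{-\beta(s-s')}\eta_m(s')\,ds' .
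\]
Let $p_{\pm(1,0)}=e_2$, $p_{\pm(0,1)}=e_1$ and $p_{\pm(1,1)}=\theta(e_1-e_2)$. Our flow is
\begin{equation}\label{example}
u_t(x)=a\re\big[e^{it}f(\delta t,x)\big],\qquad f(s,x)=\sum_m\zeta_m(s)e^{im\cdot x}p_m,\qquad a^2=\frac{2\delta(1+\tau_*^2)}{\tau_*}.
\end{equation}
It consists of standing waves with slowly varying amplitudes.

The law of each pair $(\eta_m,\zeta_m)$ is invariant under multiplication by a constant phase. Hence $u$ is homogeneous, and $\xi_t=e^{it}(\eta(\delta t),\zeta(\delta t))$ is a stationary Ornstein--Uhlenbeck process. So (H1) and (H2) hold. The spectral density of $\zeta_m$ is positive everywhere, so (H3) holds whenever $\theta>0$.

From now on $\tau=\tau_*$. We shall see that, on the time scale $s=\delta t$, the particle follows the flow $\Phi_s$ of the equation
\begin{equation}\label{averaged}
\frac{dX}{ds}=G(s,X),\qquad G=-\re\big[(\bar f\cdot\nabla)f\big]-\frac1\tau\im\big[(\bar f\cdot\nabla)f\big].
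\end{equation}

\subsection{The Averaged Dynamics}

\begin{proposition}\label{contract}
There is $S>0$ such that, for all sufficiently large $\tau$ and $\beta$ and all sufficiently small $\theta$,
\[
\Gamma:=E\sup_xE\big[\log\|D\Phi_S(x)\|\ \big|\ \eta(0),\zeta(0)\big]\le-1 .
\]
\end{proposition}

\begin{proof}
Fix $S$, and let $\tau\to\infty$, $\beta\to\infty$ and $\theta\to0$. Then $\zeta\to\eta$ uniformly on $[0,S]$, almost surely. Hence $\log\|D\Phi_S(x)\|$ converges uniformly in $x$. Its absolute value is at most $C\int_0^S|\zeta|^2ds$, which is bounded in $L^2$. So the convergence also holds in $L^1$.

It therefore suffices to consider the limiting equation, in which $\zeta=\eta$, $\theta=0$ and the last term of \eqref{averaged} is absent. For that equation we show that $E\log\|D\Phi_S(X_0)\|\le-2$ when $S$ is large, uniformly over $\F_0$-measurable starting points $X_0$.

Write $\eta_{\pm1}=\eta_{(\pm1,0)}$ and $\eta_{\pm2}=\eta_{(0,\pm1)}$, and let $|\eta|^2$ be the sum of their four squared moduli. In the limiting equation $f=(f_1(x_2),f_2(x_1))$, with $f_j''=-f_j$. Thus
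\[
\re\big[(\bar f\cdot\nabla)f\big]=\re\big(\bar f_2f_1',\ \bar f_1f_2'\big)=\nabla\Omega,\qquad \Omega=-\re\big(\bar f_2'f_1'\big).
\]
Multiplying out,
\[
\Omega=\re\big[Q_+e^{i(x_1+x_2)}+Q_-e^{i(x_1-x_2)}\big],
\]
where
\[
Q_+=\eta_1\bar\eta_{-2}+\bar\eta_{-1}\eta_2,\qquad Q_-=-\eta_1\bar\eta_2-\bar\eta_{-1}\eta_{-2}.
\]
The equation decouples in the orthogonal coordinates $Y_\pm=X_1\pm X_2$. Put $\Psi_\pm=2Q_\pm e^{iY_\pm}$, and note that $|\Psi_\pm|\le|\eta|^2$. Then $dY_\pm/ds=\im\Psi_\pm$, and
\[
\log\|D\Phi_S\|=\max(l_+,l_-),\qquad l_\pm=\int_0^S\re\Psi_\pm\,ds .
\]

We drop the subscript. By It\^o's formula,
\begin{equation}\label{ito}
d\Psi=(-2\Psi+i\Psi\im\Psi)\,ds+d\mathcal N .
\end{equation}
Here $\mathcal N$ is a martingale whose real and imaginary parts each have quadratic variation $4\int|\eta|^2ds$. The real part of \eqref{ito} gives
\begin{equation}\label{lneg}
l=-\frac12\int_0^S(\im\Psi)^2\,ds+O(\sqrt S).
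\end{equation}
The error here and below is measured in $L^2$, uniformly in $X_0$. Applying It\^o's formula to $(\im\Psi)^2$, we get
\[
4\int_0^S|\eta|^2\,ds=2\int_0^S(2-\re\Psi)(\im\Psi)^2\,ds+O(\sqrt S).
\]
The integral on the right is at most
\[
\Big(\int_0^S(\im\Psi)^2\,ds\Big)^{1/2}\Big(\int_0^S(2+|\eta|^2)^2|\eta|^4\,ds\Big)^{1/2}.
\]
By the ergodic theorem for $\eta$, there is therefore $c>0$ such that
\[
P\Big\{\int_0^S(\im\Psi_\pm)^2\,ds\ge cS\ \text{ for both signs}\Big\}\longrightarrow1
\]
as $S\to\infty$, uniformly in $X_0$. By \eqref{lneg}, $E\max(l_+,l_-)\le-cS/4$ for large $S$.
\end{proof}

\subsection{The Full Dynamics}

Fix $S$, $\tau$, $\beta$ and $\theta>0$ as in Proposition \ref{contract}. Constants may now depend on these parameters. We measure a tangent vector $(\rho,\dot\rho)$ by the Euclidean norm of $(w,\dot\rho)$, where $w=\rho+\tau\dot\rho$. In this norm, let $J$ denote the derivative of the flow of \eqref{particle} over the interval $[0,S/\delta]$.

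The following proposition is deterministic. It remains valid, with the same constants, if $e^{it}$ in \eqref{example} is multiplied by a constant phase.

\begin{proposition}\label{compare}
Let $R\ge1$ and $\delta\le1$. Suppose that $|\zeta|+|\zeta'|\le R$ on $[0,S]$ and that $|v_0|\le CaR$. Then
\[
\log\|J\|\le\log\|D\Phi_S(x_0)\|+e(\delta,R),
\]
where $0\le e(\delta,R)\le CR^3$. For each fixed $R_0$, $e(\delta,R)\to0$ as $\delta\to0$, uniformly in $R\le R_0$.
\end{proposition}

\begin{proof}
By \eqref{duhamel}, $|v_t|\le CaR$ on the whole interval. Define
\[
k(t,x)=a\im\big[e^{it}f(\delta t,x)\big],\qquad h(t,x)=a\re\Big[\frac{e^{it}f(\delta t,x)}{1+i\tau}\Big].
\]
Both $\partial_tk-u$ and $\tau\partial_th+h-u$ are $O(a\delta R)$, together with their spatial derivatives. Put $X=x+\tau v-k(t,x)$ and $r=v-h(t,x)$. Then
\begin{equation}\label{normal}
\dot X=-(v\cdot\nabla)k+O(a\delta R),\qquad \tau\dot r=-r-\tau(v\cdot\nabla)h+O(a\delta R).
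\end{equation}
The variations of $X$ and $r$ are $\Xi=w-(\nabla k)\rho$ and $q=\dot\rho-(\nabla h)\rho$. They satisfy
\begin{equation}\label{variation}
\begin{aligned}
\dot\Xi&=-(\nabla k)\dot\rho-\big((v\cdot\nabla)\nabla k\big)\rho+O(a\delta R|\rho|),\\
\tau\dot q&=-q-\tau(\nabla h)\dot\rho-\tau\big((v\cdot\nabla)\nabla h\big)\rho+O(a\delta R|\rho|).
\end{aligned}
\end{equation}

Recall that $a^2$ is a constant multiple of $\delta$. Suppose first that $aR\le c_0$, where $c_0$ is a small constant. Then $|\Xi|+|q|$ is comparable to $|w|+|\dot\rho|$. Substituting $\dot\rho=q+(\nabla h)\rho$ into \eqref{variation}, we find
\begin{equation}\label{gronwall}
|\dot\Xi|+|\tau\dot q+q|\le CaR|q|+Ca^2R^2|\Xi| .
\end{equation}
Hence $\frac{d}{dt}(|\Xi|+\tau|q|)\le Ca^2R^2|\Xi|$, and so $\log\|J\|\le CR^2$.

If instead $aR>c_0$, then $\delta^{-1}\le CR^2$. The linearization of \eqref{particle} gives directly $\log\|J\|\le C(1+aR)/\delta\le CR^3$. In both cases $\log\|D\Phi_S\|\ge-CR^2$. This proves the bound $e\le CR^3$.

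Now let $R\le R_0$ and $\delta\to0$, and take an initial tangent vector of norm one. We have just seen that $\Xi$ and $q$ stay bounded. By \eqref{normal} and \eqref{gronwall},
\[
r=O(ae^{-t/\tau}+a^2),\qquad q=O(e^{-t/2\tau}+a^2).
\]
Also $x=X+O(a)$ and $\rho=\Xi+O(a+|q|)$. Put $\mathcal G=-(h\cdot\nabla)k$. Equations \eqref{normal} and \eqref{variation} become
\[
\dot X=\mathcal G(t,X)+O(a^3+ae^{-t/2\tau}),\qquad \dot\Xi=\nabla\mathcal G(t,X)\,\Xi+O(a^3+ae^{-t/2\tau}).
\]
The integrals of the error terms over $[0,S/\delta]$ are $O(a)$.

The part of $\mathcal G$ which does not oscillate is
\[
-\frac{a^2}{2}\re\frac{(\bar f\cdot\nabla)f}{\tau+i}=\delta\,G(\delta t,x).
\]
The remaining part has the form $\delta\re[e^{2it}G_2(\delta t,x)]$, where $G_2$ is smooth in $x$ and $C^1$ in its first argument. After an integration by parts, it contributes $O(\delta)$ to the integrated equations. Gronwall's inequality gives, for $s\le S$,
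\[
X(s/\delta)=\Phi_s(x_0)+O(a),\qquad \Xi(s/\delta)=D\Phi_s(x_0)w_0+O(a).
\]
At the final time, $w=\Xi+O(a)$ and $\dot\rho=O(a)$. So $J$ differs by $O(a)$ from the map $(w_0,\dot\rho_0)\mapsto(D\Phi_S(x_0)w_0,0)$. Since $\|D\Phi_S\|$ is bounded below, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem4}]
Let $t_n=nS/\delta$. Let $J^{(n)}$ be the derivative of the flow of \eqref{particle} over $[t_n,t_{n+1}]$, and let $\Phi^{(n)}$ be the flow of \eqref{averaged} from time $nS$ to time $(n+1)S$. Set
\[
R_n=1+\sup_{[nS,(n+1)S]}\big(|\zeta|+|\zeta'|\big)+\frac1\tau\int_{-\infty}^{t_n}e^{-(t_n-t)/\tau}|\zeta(\delta t)|\,dt .
\]
This sequence is stationary and ergodic, and its moments are bounded uniformly in $\delta$. By \eqref{duhamel}, $|v_{t_n}|\le CaR_n$ for all large $n$. For such $n$, Proposition \ref{compare} gives
\[
\log\|J^{(n)}\|\le\Lambda_n+e(\delta,R_n),\qquad \Lambda_n=\log\|D\Phi^{(n)}(x_{t_n})\| .
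\]

Since $|\Lambda_n|\le CR_n^2$, the differences $\Lambda_n-E[\Lambda_n\mid\F_{t_n}]$ obey the strong law of large numbers for martingales. By the Markov property, $E[\Lambda_n\mid\F_{t_n}]$ is bounded above by a stationary ergodic sequence with mean $\Gamma$. Hence, almost surely,
\[
\limsup_{n\to\infty}\frac1n\sum_{j<n}\log\|J^{(j)}\|\le\Gamma+E\,e(\delta,R_0).
\]
By Proposition \ref{compare} and the uniform moment bounds, $E\,e(\delta,R_0)\to0$ as $\delta\to0$. For small $\delta$ the right side is thus at most $-1/2$.

Between $t_n$ and $t_{n+1}$, the logarithm of the norm increases by at most $CR_n/\delta$, which is $o(n)$ almost surely. The theorem follows with $c=\delta/(2S)$.
\end{proof}

\begin{remark}
The proof of contraction also applies when $\theta=0$; the diagonal modes serve only to ensure (H3). For $\theta=0$, the field $u_t$ is an eigenfunction of the Laplacian, so $u\cdot\nabla u$ is a gradient. It is then an exact solution of the Navier--Stokes equations with the Gaussian force $\partial_tu-\nu\Delta u$, which is correlated in time.
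\end{remark}

\section{Conclusions}

For large Stokes times, the white noise equation describes heavy particles in any homogeneous, mixing and nondegenerate incompressible flow. It determines the whole Lyapunov spectrum to leading order, as well as the statistics of velocity differences. The particles are chaotic, with $d$ positive exponents, and a cloud of them becomes uniform in the time-averaged sense of Theorem \ref{theorem2}. These conclusions hold for the two-dimensional stochastic Navier--Stokes equations at every viscosity.

At intermediate Stokes times, even the sign of the top exponent depends on the temporal structure of the flow. A flow whose energy is concentrated near a nonzero frequency can make heavy particles coalesce, although it preserves volume and is statistically the same at every point.

Several questions remain. We have not determined the sign of the top exponent for \eqref{NS} at intermediate $\tau$. Theorem \ref{theorem4} shows that it cannot be deduced from (H1)--(H3) alone. Our estimates are also not uniform in the viscosity. Finally, Theorem \ref{theorem2} concerns fixed length scales. It would be interesting to know whether the limiting spatial distribution has a density for each fixed large $\tau$.

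\section{Appendix}

The parameters of the flow \eqref{example} are chosen in the following order.
\begin{enumerate}
\item The horizon $S$ is taken so large that $E\max(l_+,l_-)\le-2$ for the limiting equation in Proposition \ref{contract}.
\item The constants $\tau_*$ and $\beta$ are taken so large, and $\theta>0$ so small, that $\Gamma\le-1$.
\item The rate $\delta$ is taken so small that $E\,e(\delta,R_0)\le1/2$.
\item The amplitude $a$ is then given by \eqref{example}.
\end{enumerate}
After these choices the flow is fixed. Theorems \ref{theorem1} and \ref{theorem2} apply to it as $\tau\to\infty$.

\end{document}
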